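\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{brule}{Branching rule}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\Ostar}[1]{\O^*\left(#1\right)}
\newcommand{\Cube}{\mathcal{C}}
\newcommand{\Part}{\mathcal{P}}
\newcommand{\Types}{\mathcal{T}}
\newcommand{\Line}{\mathcal{L}}

\title{Solving Max-Cut Faster than $2^{\omega n/3}$\\ and Max-3-SAT Faster than $1.89^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study exact algorithms for \textsc{Max-Cut}, \textsc{Max-2-SAT} and \textsc{Max-3-SAT} on $n$ vertices or variables, with no restriction on the number of edges or clauses. In 2004 Williams solved the first two problems in $2^{\omega n/3+o(n)}$ time, where $\omega$ is the exponent of matrix multiplication. The optimality of this bound has since been used as a hardness hypothesis.

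We refute the hypothesis: whatever the value of $\omega$ is, both problems can be solved in randomized $\Ostar{2^{(\omega/3-\epsilon)n}}$ time for an absolute constant $\epsilon>0$. Without fast matrix multiplication, and for arbitrary integer weights, we solve them in $\Ostar{1.5932^n}$ time. The bound of Williams would match this only if $\omega<2.016$. The same method solves weighted \textsc{Max-3-SAT} in $\Ostar{1.8895^n}$ time, which improves the recent bound $2^{0.99n}\approx 1.986^n$ for the unweighted problem.
\end{abstract}

\section{Introduction}

In the \textsc{Max-Cut} problem we are given a graph on $n$ vertices and have to divide the vertices into two parts so that as many edges as possible go between the parts. In \textsc{Max-$k$-SAT} we are given clauses of length at most $k$ over $n$ variables and have to satisfy as many of them as possible. In the weighted versions, edges and clauses carry integer weights written in binary.

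All these problems ask for the maximum of a polynomial of low degree on the Boolean cube, and in this form they appear under several other names. The quadratic case is known as \textsc{Quadratic Unconstrained Binary Optimization} in operations research and as the ground state problem of the Ising model in physics.

Brute force takes $\Ostar{2^n}$ time. Williams~\cite{Wil} reduced \textsc{Max-Cut} and \textsc{Max-2-SAT} to finding a triangle in a graph on $\O(2^{n/3})$ vertices. This gives time $2^{\omega n/3+o(n)}$ for polynomially bounded weights, which is $\Ostar{1.731^n}$ with the bound $\omega<2.372$ of~\cite{ADV} and would be about $1.5874^n$ if $\omega=2$.

The area changed considerably in 2026 (see Table~\ref{table}). The subexponential algorithms for $k$-SAT announced by Anthropic and OpenAI give subexponential algorithms for \emph{sparse} instances of our problems, but they do not apply to dense ones; see the accounts in~\cite{ALSX,Kut,Maj}. For dense \textsc{Max-3-SAT} the first $\Ostar{(2-\epsilon)^n}$ algorithms came from the refutations of the hyperclique hypothesis~\cite{ALPPW,CIMY,Fis}. The best explicit bound we know of is $\O(2^{0.99n})$, due to Chan et al.~\cite{CIMY}. Their method would give $2^{0.95n}$ if $\omega=2$.

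\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Problem & Weights & Time & Reference\\
\hline
\textsc{Max-Cut}, \textsc{Max-2-SAT} & polynomial & $2^{\omega n/3+o(n)}$ & \cite{Wil}\\
 & polynomial & $2^{(\omega/3-\epsilon)n}$ & Theorem~\ref{thm:omega}\\
 & arbitrary & $2^{0.672n}$ & Theorem~\ref{thm:quad}\\
\hline
\textsc{Max-3-SAT} & none & $2^{n-n/\mathrm{polylog}\,n}$ & \cite{ACW}\\
 & none & $2^{(1-\epsilon)n}$ & \cite{ALPPW,Fis}\\
 & none & $2^{0.99n}$ & \cite{CIMY}\\
 & arbitrary & $2^{0.918n}$ & Theorem~\ref{thm:cubic}\\
\hline
\end{tabular}
\caption{Running times on instances of arbitrary density, up to polynomial factors.}\label{table}
\end{table}

To our knowledge, these developments have left the following hypothesis open.

\begin{hypothesis}\label{hyp}
For no $\epsilon>0$ can \textsc{Max-2-SAT} be solved in randomized $\Ostar{2^{(\omega/3-\epsilon)n}}$ time.
\end{hypothesis}

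Bennett et al.~\cite{BGS} derive a lower bound for the closest vector problem from the optimality of Williams's algorithm. Abboud et al.~\cite{ABV} cite the lack of a faster algorithm for \textsc{Max-Cut} in support of the $k$-Clique conjecture. Alman and Vassilevska Williams~\cite{AV} state a version for sparse formulas, and that version is refuted by the new $k$-SAT algorithms~\cite{Maj}.

We attack Hypothesis~\ref{hyp} with a scheme resembling the one that Bliznets and Sagunov~\cite{BS} designed for \textsc{Target Set Selection}. They branch as long as branching shrinks the search space, and they read the failure of the branching rule as structure. This structure lets them list a small family of stand-ins for the solution, in their case minimal partial vertex covers. They then guess a few counts and complete each stand-in. Our outline is similar, although none of their graph-theoretic lemmas applies here. Our branching rule fails only when the solution $x$ looks independent of most other good assignments $y$. Our stand-ins are the two halves $(x+y)/2$ and $(x-y)/2$. For a quadratic objective these halves do not interact, so they can be listed separately.

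Three ingredients are borrowed. Passing to the sum and difference of two spin configurations is the duplicate-variable trick of statistical mechanics~\cite{Gin}. Keeping only a few of the many decompositions of a solution is the representation technique of Howgrave-Graham and Joux~\cite{HJ}. The depth of our branching is bounded by an energy increment, as in the work of Frieze and Kannan~\cite{FK}.

\textbf{Our results.} All our algorithms are randomized with bounded error and use exponential space.

\textsc{Max-Cut} and \textsc{Max-2-SAT} can be solved in time
\begin{itemize}
\item $\Ostar{2^{(\omega/3-10^{-8})n}}$ if the weights are polynomially bounded, so Hypothesis~\ref{hyp} is false;
\item $\Ostar{1.5932^n}$ for arbitrary weights, without fast matrix multiplication.
\end{itemize}

\textsc{Max-3-SAT} can be solved in time
\begin{itemize}
\item $\Ostar{1.8895^n}$ for arbitrary weights, without fast matrix multiplication.
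\end{itemize}

The second bound is better than the first unless $\omega<2.016$. The first is needed to refute the hypothesis for every possible $\omega$, including $\omega=2$. We do not obtain a bound below $2^{2n/3}$ that is independent of $\omega$.

\section{Preliminaries}

\subsection{Notation and problem definition}

A \emph{block} is a set $V\subseteq[n]$. Its \emph{cube} $\Cube(V)$ consists of the vectors in $\{-1,0,1\}^n$ with support exactly $V$. We consider the following problem.

\begin{center}
\begin{tabular}{lp{9cm}}
\multicolumn{2}{l}{\textsc{Degree-$k$ Maximization}}\\
\textbf{Input:} & A multilinear polynomial $f$ of degree at most $k$ in $n$ variables with integer coefficients, and an integer $\tau$.\\
\textbf{Question:} & Is there $x\in\Cube([n])$ with $f(x)\ge\tau$?
\end{tabular}
\end{center}

After scaling by $2^k$, weighted \textsc{Max-$k$-SAT} is a special case, and so is \textsc{Max-Cut} for $k=2$. An optimal assignment can be recovered by binary search and by fixing variables one at a time. A \emph{form} is a polynomial $Q(x)=\sum_{i<j}w_{ij}x_ix_j$. For $k=2$ we may assume that $f$ is a form, by multiplying the linear terms by one new variable and moving the constant term into $\tau$.

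Let $\ell\ge n$ bound the input length, so that all values and thresholds below have $\O(\ell)$ bits. The $\O^*$ notation hides a polynomial in $\ell$, whose degree may depend on fixed constants. A probability is \emph{negligible} if it is $2^{-\Omega(\ell^2)}$. Our procedures are nested to constant depth and make $2^{\O(\ell)}$ calls, so by the union bound we may assume that no negligible event occurs.

Logarithms are binary, and $H$ is the binary entropy function. We put $h(t)=H(\frac{1+t}{2})$ for $t\in[-1,1]$. We use the standard estimates
\begin{equation}\label{eq:entropy}
\sum_{i\le\alpha m}\binom mi\le 2^{H(\alpha)m}\quad(\alpha\le\tfrac12),
\qquad h(t)\le 1-\frac{t^2}{2\ln 2}\le 1-0.72t^2 .
\end{equation}

Let $\Part$ be a partition of $V$ into a constant number of \emph{classes}. A \emph{cell} of $\Part$ is a nonempty set $\Gamma$ consisting of all $x\in\Cube(V)$ that have a prescribed average $p_U$ on each class $U\in\Part$. The \emph{energy} of $\Gamma$ is $z(\Gamma)=\sum_U|U|p_U^2$. There are polynomially many cells of $\Part$, and each can be enumerated and sampled efficiently. We have $0\le z(\Gamma)\le|V|$ and
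\begin{equation}\label{eq:cell}
\log|\Gamma|\le\sum_U|U|h(p_U)\le|V|-0.72z(\Gamma).
\end{equation}

\subsection{Soft ranks and partners}

In this subsection $\Omega$ is a cube or a cell, and $f$ is an integer polynomial.

\begin{definition}
The \emph{soft rank} of an integer $\tau$ in $\Omega$ is
$$R(\Omega,\tau)=\inf_{\beta\ge0}\ \sum_{x\in\Omega}2^{\beta(f(x)-\tau)}.$$
A \emph{lister} for $\Omega$ with \emph{overhead} $T\ge1$ is an algorithm that, given $\tau$, outputs the set $\{x\in\Omega: f(x)\ge\tau\}$ in $\Ostar{T+R(\Omega,\tau)}$ time. With negligible probability it may err or exceed this time.
\end{definition}

The soft rank is at least the size of the output. It does not increase when $\tau$ grows or $\Omega$ shrinks, and it is zero if $\tau>\max_\Omega f$. Brute force is a lister with overhead $|\Omega|$.

\begin{lemma}\label{lem:lister}
Suppose that $\Omega$ has a lister with overhead $T$. Then
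\begin{enumerate}
\item $\max_\Omega f$ can be computed in $\Ostar{T}$ time;
\item after preprocessing in $\Ostar{T}$ time, $\Omega$ has a lister with overhead $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Run the lister with an $\Ostar{T}$ time limit that suffices whenever $R(\Omega,\tau)\le T$. Such a run finishes with empty output if and only if $\tau>\max_\Omega f$. Binary search proves the first statement.

For the second, if the run finishes for a threshold below all values of $f$, store its output. Otherwise binary search finds $\tau_0$ such that the run for $\tau_0$ finished and the run for $\tau_0-1$ did not, and we store the output for $\tau_0$. The stored list is sorted by $f$, so a query $\tau\ge\tau_0$ is answered by reading its prefix. For $\tau<\tau_0$ we have $R(\Omega,\tau)>T$, and the original lister takes $\Ostar{R(\Omega,\tau)}$ time.
\end{proof}

Fix a \emph{budget} $K$ with $1\le K\le|\Omega|$. Put $N_j=2^{-j}|\Omega|$, and let $J$ be such that $K\le N_J<2K$. For $j=0,\dots,J$, draw $\ell^22^j$ random points of $\Omega$ and let $\theta_j$ be the $\ell^2$-th largest of their values. The elements of $Y_j=\{y\in\Omega:f(y)\ge\theta_j\}$ are called \emph{partners}. Except with negligible probability,
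\begin{equation}\label{eq:quantile}
|Y_j|\ge N_j/2\qquad\text{and}\qquad|\{y\in\Omega:f(y)>\theta_j\}|\le2N_j.
\end{equation}
Indeed, by the Chernoff bound, the largest set $\{f\ge t\}$ of size below $N_j/2$ gets fewer than $\ell^2$ samples, and the smallest such set of size above $2N_j$ gets at least $\ell^2$. Computing all $\theta_j$, or drawing a random element of $Y_j$, takes $\Ostar{|\Omega|/K}$ time.

The next lemma says that for some $j$ there are few pairs whose total value is as large as that of a solution and its partner.

\begin{lemma}\label{lem:partners}
Let $L=K+R(\Omega,\tau)$. There are $j\le J$ and $\beta\ge0$ such that
$$\sum_{x,y\in\Omega}2^{\beta(f(x)+f(y)-\tau-\theta_j)}=\O(n^2LN_j).$$
\end{lemma}
\begin{proof}
If $|\Omega|\le2L$, take $j=0$ and $\beta=0$. Otherwise put
$$S(\beta)=\sum_{x\in\Omega}2^{\beta(f(x)-\tau)},\qquad M(\beta)=\max_{i\le J}N_i2^{\beta(\theta_i-\tau)}.$$
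Choose $\beta_0$ with $S(\beta_0)\le L$. By~\eqref{eq:quantile}, $M(\beta_0)\le2S(\beta_0)\le2L$, while $M(0)=|\Omega|>2L$. Hence $M(\beta)=2L$ for some $\beta\in[0,\beta_0]$. We bound $S(\beta)$ in three parts.

The points with $f(x)\ge\tau$ contribute at most $S(\beta_0)\le L$. The points with $\theta_J<f(x)<\tau$ contribute at most $2N_J\le4L$. Assign each remaining point to the least $i$ with $f(x)\le\theta_i$. At most $4N_i$ points are assigned to $i$, since for $i>0$ they satisfy $f(x)>\theta_{i-1}$. So they contribute at most $4M(\beta)=8L$. In total $S(\beta)=\O(nL)$.

Let $j$ attain the maximum in $M(\beta)$. The sum in the statement equals $S(\beta)^2\,2^{\beta(\tau-\theta_j)}=S(\beta)^2N_j/(2L)$.
\end{proof}

\section{Algorithm for listing good assignments}\label{sec:general}

Let $\Part$ be a partition of $V$, and let $\Omega$ be $\Cube(V)$ or a cell of $\Part$. The \emph{type} $\pi$ of a pair $(x,y)\in\Omega^2$ records the averages $p_U,q_U,\rho_U$ of $x_i$, $y_i$ and $x_iy_i$ on every class $U$. There are polynomially many types. A type is \emph{$\delta$-independent} if
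$$\sum_U|U|\cdot|\rho_U-p_Uq_U|\le\delta n.$$

Let $D(x,y)=\{i:x_i\ne y_i\}$. A \emph{split} of type $\pi$ is a set $D\subseteq V$ with $|D\cap U|=|U|(1-\rho_U)/2$ for all $U$. We denote the number of these sets by $s(\pi)$. For $D\subseteq V$ put
$$Z_D(\beta,\sigma)=\sum_{x,y\in\Omega:\ D(x,y)=D}2^{\beta(f(x)+f(y)-\sigma)}.$$

\begin{definition}
A \emph{solver} for $(\pi,D)$ with \emph{overhead} $T\ge1$ receives an integer $\sigma$. It outputs a subset of $\Omega$ that contains $x$ for every pair $(x,y)$ of type $\pi$ with $D(x,y)=D$ and $f(x)+f(y)\ge\sigma$. It runs in $\Ostar{T+\inf_{\beta\ge0}Z_D(\beta,\sigma)}$ time, and may fail with negligible probability.
\end{definition}

In this section we build a lister for a set $\Omega_0$ from solvers. The algorithm has two modes. In the \emph{global} mode, $\Omega_0$ is a cube and always $\Omega=\Omega_0$. In the \emph{local} mode, $\Omega_0$ is a cell and $\Omega$ ranges over cells $\Omega\subseteq\Omega_0$ with $z(\Omega)\ge z(\Omega_0)$. In both modes all partitions have a bounded number of classes, where the bound depends only on $\delta$ and on the initial number of classes.

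\begin{theorem}\label{thm:general}
Fix $\delta>0$ and a mode, and let $|\Omega_0|\le K^2$. Suppose that for all such $\Omega$ and $\Part$, every split of every $\delta$-independent type $\pi$ has a solver with overhead $\O(K^2/s(\pi))$. Then $\Omega_0$ has a lister with overhead $K$.
\end{theorem}

The algorithm has three stages. Stage I branches until the assignment we look for is independent of most partners. Stage II guesses where it differs from one of them. Stage III solves the guessed splits.

For a set $\Types$ of types, we call $x\in\Omega$ \emph{$\Types$-typical} if for every $j\le J$ the pair $(x,y)$ has a type in $\Types$ for at least half of all $y\in Y_j$.

\subsection{Stage I}

We build a branching tree whose nodes are cells. In the local mode we start from $\Omega_0$. In the global mode we start from each cell of the partition $\{V\}$. At a node $\Gamma$ with partition $\Part$ we put $\Omega=\Gamma$ in the local mode and $\Omega=\Omega_0$ in the global mode. If $|\Omega|\le K$, we solve the node by brute force. Otherwise we compute $\theta_0,\dots,\theta_J$ for $\Omega$ and apply the following rule.

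\begin{brule}\label{rule}
Draw $\ell^2$ random partners from each $Y_j$. For each drawn $y$, divide every class of $\Part$ in two according to the signs of $y$. Create a branch for every cell $\Gamma'\subseteq\Gamma$ of the new partition with $z(\Gamma')\ge z(\Gamma)+\delta^2n$.
\end{brule}

Energy never exceeds $n$, so the depth of the tree is at most $1/\delta^2$. Hence the tree has polynomially many nodes, and it is built in $\Ostar{K+|\Omega_0|/K}=\Ostar{K}$ time.

\begin{claim}\label{cl:typical}
Every $x\in\Omega_0$ belongs to a node that is solved by brute force, or to a node where $x$ is typical for the set of $\delta$-independent types.
\end{claim}
\begin{proof}
Suppose that $x\in\Gamma$ is not typical. Except with negligible probability, the rule draws some $y$ such that the type of $(x,y)$ is not $\delta$-independent. We show that $x$ then belongs to a child of $\Gamma$, which proves the claim.

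Note that $z(\Gamma)$ is the squared length of the projection of $x$ onto the space of vectors constant on the classes. For $i\in U$ put $u_i=\pm(y_i-q_U)$, with the sign of $\rho_U-p_Uq_U$. The vector $u$ is orthogonal to that space and is constant on the new classes. Moreover, $\|u\|^2\le n$ and $\langle x,u\rangle>\delta n$. So the new cell of $x$ has energy greater than $z(\Gamma)+\delta^2n$.
\end{proof}

Stages II and III are performed at every node not solved by brute force, including the inner nodes. For later use we describe them for an arbitrary set $\Types$ of types such that all splits of each $\pi\in\Types$ have solvers with overhead $\O(K^2/s(\pi))$.

\subsection{Stage II}

For each $j\le J$ we start $\ell^2$ independent \emph{runs}. A run selects each pair $(\pi,D)$, where $\pi\in\Types$ and $D$ is a split of type $\pi$, independently with probability $\min\{1,\ell^2/N_j\}$. We use only the following properties of the selection.
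\begin{enumerate}
\item[(S1)] Each pair is selected $\Ostar{1/N_j}$ times in expectation.
\item[(S2)] Except with negligible probability, every $\Types$-typical $x$ has a partner $y\in Y_j$ such that the type of $(x,y)$ is selected together with $D(x,y)$.
\item[(S3)] The selection takes expected time $\Ostar{K}$, plus polynomial time per selected pair.
\end{enumerate}

Property (S1) is clear. For (S2), a typical $x$ has at least $N_j/4$ partners with a type in $\Types$, and they give different sets $D(x,y)$. All of them are missed with probability at most $e^{-\ell^2/4}$. For (S3), number the splits of each type and jump from one selected split to the next by a geometrically distributed step.

\subsection{Stage III}

A run with index $j$ calls the solver with $\sigma=\tau+\theta_j$ for every selected pair, and keeps the returned points with $f(x)\ge\tau$. We execute all runs in parallel and take the output of the first one that finishes.

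\begin{claim}\label{cl:runs}
Stages II and III output every $\Types$-typical $x\in\Omega$ with $f(x)\ge\tau$, and take $\Ostar{K+R(\Omega,\tau)}$ time.
\end{claim}
\begin{proof}
By (S2), every run that finishes outputs all such points. To bound the time, take $L$, $j$ and $\beta$ from Lemma~\ref{lem:partners}. By (S1) and (S3), the expected time of a run with this index is, up to a polynomial factor, at most
$$K+\frac1{N_j}\sum_{\pi\in\Types}\Big(K^2+\sum_{D\subseteq V}Z_D(\beta,\tau+\theta_j)\Big).$$
The inner sum is the sum bounded in Lemma~\ref{lem:partners}, and $N_j\ge K$. So the expression is $\Ostar{L}$. By Markov's inequality, each of the $\ell^2$ runs with index $j$ finishes within twice its expected time with probability at least $1/2$. The probability that none does is negligible.
\end{proof}

Since $R(\Omega,\tau)\le R(\Omega_0,\tau)$ at every node, Claims~\ref{cl:typical} and~\ref{cl:runs} prove Theorem~\ref{thm:general}. Note that the algorithm never needs to know $\beta$ or the soft rank.

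\section{Algorithms for arbitrary weights}

\subsection{Halves of a pair}

The \emph{halves} of a pair $(x,y)$ are $a=(x+y)/2$ and $b=(x-y)/2$. Their supports are $V\setminus D$ and $D$, where $D=D(x,y)$, and we call these sets the \emph{sides} of the split. For a fixed type $\pi$ and a split $D$ of this type, the halves range over a product $\Gamma^+\times\Gamma^-$ of two cells. The cell $\Gamma^+$ has classes $U\setminus D$ with averages $\frac{p_U+q_U}{1+\rho_U}$. The cell $\Gamma^-$ has classes $U\cap D$ with averages $\frac{p_U-q_U}{1-\rho_U}$. Empty classes are dropped. From now on we write
$$v=|V|,\qquad e=|V\setminus D|,\qquad d=|D|,\qquad t=e-d=\sum_U|U|\rho_U.$$

The sides may have different sizes, and the larger one is more expensive to process. The following lemma shows that after Stage I this is compensated by the energy of its cell.

\begin{lemma}\label{lem:count}
For every $\eta>0$ there is $\delta\in(0,\eta]$ such that every $\delta$-independent type $\pi$ satisfies
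\begin{align}
\log s(\pi)+\log|\Gamma^+|&\le\tfrac32v-0.94t+\eta n,\label{eq:a}\\
\log s(\pi)+\tfrac34d&\le\tfrac32v-0.94t+\eta n,\label{eq:b}\\
\log s(\pi)+\tfrac34e-0.47z(\Gamma^+)&\le\tfrac{11}8v-0.55t+\eta n,\label{eq:c}\\
\log s(\pi)+\tfrac{11}{16}e-\tfrac3{16}z(\Gamma^+)&\le\tfrac{43}{32}v+\eta n.\label{eq:d}
\end{align}
The same holds with $(\Gamma^+,e,d,t)$ replaced by $(\Gamma^-,d,e,-t)$.
\end{lemma}
\begin{proof}
The last statement follows by replacing $y$ with $-y$. We use $\log s(\pi)\le\sum_U|U|h(\rho_U)$ and the first bound of~\eqref{eq:cell}. Each inequality then takes the shape $\sum_U|U|G(p_U,q_U,\rho_U)\le\eta n$, where $G$ is continuous on the compact set of distributions of a pair of signs. By uniform continuity there is a constant $C$ with $|G(p,q,\rho)-G(p,q,pq)|\le\eta/2+C|\rho-pq|$. So for small $\delta$ it suffices to show that $G\le0$ when $\rho=pq$.

Inequality~\eqref{eq:b} follows from $1-0.72\rho^2+\frac38(1-\rho)\le\frac32-0.94\rho$. This holds for all $\rho$, because $0.72\rho^2-0.565\rho+0.125$ has negative discriminant.

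For $\rho\le0$ the other three inequalities follow from $h\le1$ and $\frac{1+\rho}2\le\frac12$. Let $\rho>0$. The average of $\Gamma^+$ on the class has absolute value $\frac{|p+q|}{1+\rho}\ge\frac{2\sqrt\rho}{1+\rho}$. Hence the class contributes at least $\frac{2\rho}{1+\rho}|U|$ to $z(\Gamma^+)$.

For~\eqref{eq:a}, the contribution per coordinate is at most $h(\rho)+\frac{1+\rho}2h\big(\frac{2\sqrt\rho}{1+\rho}\big)$. This is the entropy of the sum of two independent signs with mean $\sqrt\rho$. It equals $2h(\sqrt\rho)-\frac{1-\rho}2$, which is at most $\frac32-0.94\rho$ by~\eqref{eq:entropy}.

For~\eqref{eq:c}, we need $1-0.72\rho^2+\frac38(1+\rho)-\frac{0.94\rho}{1+\rho}\le\frac{11}8-0.55\rho$. This is equivalent to $\frac{0.94}{1+\rho}+0.72(1+\rho)\ge1.645$, and the left side is at least $2\sqrt{0.6768}>1.645$.

For~\eqref{eq:d}, use $\frac\rho{1+\rho}\ge\rho-\rho^2$. The contribution per coordinate is at most $1-0.72\rho^2+\frac{11}{32}(1+\rho)-\frac38(\rho-\rho^2)\le\frac{43}{32}$.
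\end{proof}

\subsection{Algorithm for quadratic polynomials}

\begin{theorem}\label{thm:quad}
For every $\eta>0$ and every form, each cube $\Cube(V)$ has a lister with overhead $2^{43|V|/64+\eta n}$. In particular, weighted \textsc{Max-Cut} and \textsc{Max-2-SAT} can be solved in $\Ostar{1.5932^n}$ time.
\end{theorem}
\begin{proof}
We first show that for a form $Q$, listers for the two sides give a solver.

\begin{lemma}\label{lem:solver}
Let $\Omega^+=\Gamma^+$ and $\Omega^-=\Gamma^-$. If $\Omega$ is a cube, either of them may instead be the whole cube of its side. If $\Omega^+$ and $\Omega^-$ have listers with overheads $T^+$ and $T^-$, then $(\pi,D)$ has a solver with overhead $T^++T^-$.
\end{lemma}
\begin{proof}
For all $a\in\Omega^+$ and $b\in\Omega^-$ we have $a\pm b\in\Omega$ and
$$Q(a+b)+Q(a-b)=2Q(a)+2Q(b).$$
Compute $m^\pm=\max_{\Omega^\pm}Q$ by Lemma~\ref{lem:lister}. List all $a$ with $Q(a)\ge\lceil\sigma/2\rceil-m^-$ and all $b$ with $Q(b)\ge\lceil\sigma/2\rceil-m^+$. Sort the two lists, and output $a+b$ for every pair with $2Q(a)+2Q(b)\ge\sigma$.

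For every $\beta\ge0$, the soft rank in the first call is at most
$$\sum_{a\in\Omega^+}2^{\beta(2Q(a)+2m^--\sigma)}\le Z_D(\beta,\sigma).$$
The same bound holds for the second call and for the number of output pairs.
\end{proof}

Let $\Line(A,B)$ be the following statement: for every $\eta>0$ and every fixed bound on the number of classes, each cell $\Omega_0\subseteq\Cube(V)$ has a lister with overhead $2^{Av-Bz(\Omega_0)+\eta n}$. Clearly $\Line(A,B)$ implies $\Line(A,0)$ for $B\ge0$.

We prove four such statements in turn by Theorem~\ref{thm:general} in the local mode. The table gives the listers used in Lemma~\ref{lem:solver}. Under each lister is the resulting bound on $\log(s(\pi)T^\pm)$, up to an additive term $2\eta n$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|}
\hline
Statement & $\Gamma^+$ & $\Gamma^-$\\
\hline
$\Line(\frac34,0)$ & brute force & brute force\\
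 & $\frac32v-0.94t$ by~\eqref{eq:a} & $\frac32v-\frac12t$\\
\hline
$\Line(\frac34,0.47)$ & brute force & $\Line(\frac34,0)$\\
 & $\frac32v-0.94t$ by~\eqref{eq:a} & $\frac32v-0.94t$ by~\eqref{eq:b}\\
\hline
$\Line(\frac{11}{16},\frac3{16})$ & $\Line(\frac34,0.47)$ & $\Line(\frac34,0)$\\
 & $\frac{11}8v-0.55t$ by~\eqref{eq:c} & $\frac{11}8v-\frac38t$\\
\hline
$\Line(\frac{43}{64},0)$ & $\Line(\frac{11}{16},\frac3{16})$ & $\Line(\frac{11}{16},0)$\\
 & $\frac{43}{32}v$ by~\eqref{eq:d} & $\frac{43}{32}v-\frac{11}{32}t$\\
\hline
\end{tabular}
\end{center}

The entries without a reference use only $s(\pi)\le2^v$ and $d=(v-t)/2$. In the local mode $p_U=q_U$, so $\delta$-independence gives $t\ge z(\Omega)-\delta n\ge z(\Omega_0)-\eta n$. Hence in the row of $\Line(A,B)$ we have $s(\pi)T^\pm\le K^2$ for $K=2^{Av-Bz(\Omega_0)+2\eta n}$. Also $|\Omega_0|\le K^2$, by~\eqref{eq:cell} and $z(\Omega_0)\le v$. As $\eta$ is arbitrary, Theorem~\ref{thm:general} proves each row.

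A cube is the union of the $v+1$ cells of the partition $\{V\}$, so the last row gives the required lister. Finally, apply Lemma~\ref{lem:lister} and note that $2^{43/64}<1.5932$.
\end{proof}

\subsection{Algorithm for cubic polynomials}

\begin{theorem}\label{thm:cubic}
\textsc{Degree-3 Maximization}, and hence weighted \textsc{Max-3-SAT}, can be solved in $\Ostar{1.8895^n}$ time.
\end{theorem}
\begin{proof}
We apply Theorem~\ref{thm:general} to $\Cube([n])$ in the global mode. Fix $(\pi,D)$ and $a\in\Gamma^+$. In the sum $f(a+b)+f(a-b)$, all monomials with an odd number of variables in $D$ cancel. The other monomials have zero or two variables in $D$. Therefore
$$f(a+b)+f(a-b)=c_a+Q_a(b)\qquad\text{for all }b\in\Cube(D),$$
where the integer $c_a$ and the form $Q_a$ can be computed in polynomial time.

The solver goes through all $a\in\Gamma^+$. For each of them it uses Theorem~\ref{thm:quad} to list all $b\in\Cube(D)$ with $Q_a(b)\ge\sigma-c_a$, and outputs $a+b$. For every $\beta$, the soft ranks in these calls sum to at most $Z_D(\beta,\sigma)$. So the overhead of the solver is $T=|\Gamma^+|\cdot2^{43d/64+\eta n}$.

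If $t\ge0$, then $d\le n/2$, and~\eqref{eq:a} gives $\log(s(\pi)T)\le(\frac32+\frac{43}{128}+2\eta)n$. If $t<0$, then $e<n/2$, and the same bound follows from $\log(s(\pi)T)\le n+e+\frac{43}{64}(n-e)+\eta n$. Thus we can take $K=2^{(235/256+\eta)n}$. Since $2^{235/256}<1.8895$, Lemma~\ref{lem:lister} completes the proof.
\end{proof}

\section{Algorithm for bounded weights}

Even if all splits were balanced, further iteration would only take the exponent $c$ of Theorem~\ref{thm:quad} towards $2/3$, the fixed point of $c\mapsto\frac12+\frac c4$. To pass this point, we make the small blocks in the recursion repeat and process each of them once.

\begin{theorem}\label{thm:omega}
\textsc{Max-Cut} and \textsc{Max-2-SAT} with polynomially bounded weights can be solved in randomized $\Ostar{2^{(\omega/3-10^{-8})n}}$ time.
\end{theorem}

Throughout this section $Q$ is the input form, $\ell$ is polynomial in $n$, and $n$ is large enough. We put $\eta=10^{-5}$ and take $\delta$ from Lemma~\ref{lem:count}.

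\subsection{Tables for small blocks}

Let $r=\lceil0.15n\rceil$. Choose $\ell^4$ independent uniformly random affine maps $g\colon\mathbb{F}_2^n\to\mathbb{F}_2^r$, and divide them into $\ell^2$ groups of $\ell^2$ maps. We identify blocks with their indicator vectors. The values of one map on distinct blocks are uniform and pairwise independent. A block $W$ is \emph{tabulated} if
\begin{itemize}
\item $|W|\le0.135n$, or
\item $|W|\le0.175n$ and $g(W)=0$ for one of the chosen maps $g$.
\end{itemize}

To enumerate the blocks of the second kind, divide $[n]$ into two equal parts. Sort the subsets of each part by their image under the linear part of $g$ and by size, and match the two lists. This takes $\Ostar{2^{n/2}}$ time plus polynomial time per block.

We preprocess the cube of every tabulated block by Theorem~\ref{thm:quad} and Lemma~\ref{lem:lister}, so that it gets a lister with overhead $1$. We have $H(0.135)<0.571$ and $H(0.175)<0.67$, and
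$$0.571+\tfrac{43}{64}\cdot0.135+\eta<0.662,\qquad 0.67-0.15+\tfrac{43}{64}\cdot0.175+\eta<0.662.$$
So the preprocessing takes expected time $\Ostar{2^{0.662n}}$.

\subsection{Listers for larger blocks}

\begin{lemma}\label{lem:quarter}
After the preprocessing, every cube $\Cube(V)$ with $v\le0.27n$ has a lister with overhead $2^{0.165n}$.
\end{lemma}
\begin{proof}
We run the algorithm of Section~\ref{sec:general} in the global mode with $K=2^{0.165n}$, and obtain solvers from Lemma~\ref{lem:solver}. The smaller side of a split has size at most $0.135n$, so it is tabulated. Call a type \emph{uneven} if its larger side has size above $0.175n$, and \emph{even} otherwise.

For an uneven type we apply brute force to the cell of the larger side, say $\Gamma^+$. By~\eqref{eq:a} and $t=2e-v$,
$$\log(s(\pi)|\Gamma^+|)\le2.44v-1.88e+\eta n\le(0.3298+\eta)n\le\log K^2.$$
So these types have the required solvers, and we select their splits as in Stage II.

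For an even type, a split has a solver with overhead $2=\O(K^2/s(\pi))$ whenever its larger side is tabulated. We change Stage II so that only such splits are selected. The $i$-th run with index $j$ uses the $i$-th group of maps. For each map $g$ in the group, it enumerates all $W\subseteq V$ with $g(W)=0$ by linear algebra and keeps each independently with probability $16\cdot2^r/N_j$. This number is at most $1$, since $N_j\ge K$. The run then selects all pairs $(\pi,D)$ in which $\pi$ is even and $\delta$-independent and the larger side of $D$ is kept. In case of a tie we regard $D$ as the larger side.

For one map, each $W$ is kept with probability $16/N_j$, and these events are pairwise independent. This gives (S1). The expected number of enumerated blocks is $2^{v-r}\le K$, which gives (S3).

For (S2), let $x$ be typical. If at least $N_j/8$ of its partners give uneven $\delta$-independent types, the argument of Stage II applies. Otherwise at least $N_j/8$ partners give even $\delta$-independent types, and they give at least $N_j/16$ different larger sides. Let $X$ be the number of these sides kept for one map. Then $\mathbb{E}X\ge1$ and $\operatorname{Var}X\le\mathbb{E}X$, so $\Pr[X>0]\ge(\mathbb{E}X)^2/\mathbb{E}X^2\ge\frac12$. Thus all maps of the group fail with probability at most $2^{-\ell^2}$.

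Runs with the same index $j$ use different groups, so they remain independent and the proof of Claim~\ref{cl:runs} applies. This bounds the failure probability of a fixed query $(V,\tau)$, taken over the maps and the other random choices. There are $2^{\O(\ell)}$ possible queries. By Markov's inequality and the union bound, except with negligible probability the maps are such that every query fails with negligible probability. Hence the same maps can serve all queries.
\end{proof}

\begin{lemma}\label{lem:half}
After the preprocessing, every cube $\Cube(V)$ with $v\le0.5002n$ has a lister with overhead $2^{0.333n}$.
\end{lemma}
\begin{proof}
We apply Theorem~\ref{thm:general} in the global mode with $K=2^{0.333n}$, together with Lemma~\ref{lem:solver}. For a side of size at most $0.27n$ we use Lemma~\ref{lem:quarter} on its cube. Here $s(\pi)\cdot2^{0.165n}\le2^{0.6652n}\le K^2$. For a side of size above $0.27n$, say $V\setminus D$, we use $\Line(\frac34,0.47)$ on its cell. By~\eqref{eq:c},
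$$\log(s(\pi)T^+)\le1.925v-1.1e+2\eta n\le(0.665885+2\eta)n\le\log K^2,$$
as required.
\end{proof}

\subsection{Solving the whole instance}

Lemma~\ref{lem:half} handles the splits of $[n]$ that are almost balanced. If a solution has few such splits, it is correlated with a random partner, and this speeds up the algorithm of Williams. We use that algorithm in the following form.

\begin{lemma}[\cite{Wil}]\label{lem:williams}
Let $[n]$ be partitioned into blocks $V_1,V_2,V_3$, and let $X_i\subseteq\Cube(V_i)$ be given sets of size at most $N$. For a form $Q$ with polynomially bounded coefficients and any fixed $\gamma>0$, the maximum of $Q$ on $X_1+X_2+X_3$ can be found in $\Ostar{N^{\omega+\gamma}}$ time.
\end{lemma}
\begin{proof}
Write $Q$ as a sum of three functions, each depending on two of the blocks. Try all polynomially many triples of their values. Each triple is tested by finding a triangle in a tripartite graph on $X_1,X_2,X_3$.
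\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:omega}]
Let $\Omega=\Cube([n])$, $\Part=\{[n]\}$ and $K=2^{0.6665n}$. Let $\Types$ consist of the types with $|t|\le0.0004n$, and note that $t=\langle x,y\rangle$. After the preprocessing we compute $\theta_0,\dots,\theta_J$ and perform two tests. We answer yes if at least one of them accepts.

The first test runs Stages II and III for $\Types$. Both sides of each split have size at most $0.5002n$. By Lemmas~\ref{lem:solver} and~\ref{lem:half}, each split has a solver with overhead $2\cdot2^{0.333n}\le2K^2/s(\pi)$, so Claim~\ref{cl:runs} applies. The test accepts if some point is output, or if the $\Ostar{K}$ time bound for soft rank zero is exceeded. On a no-instance the soft rank is zero, and the test rejects. If there is a $\Types$-typical $x$ with $Q(x)\ge\tau$, the test accepts.

The second test draws $\ell^2$ partners from each $Y_j$. For each drawn $y$ it divides $[n]$ at random into three blocks $V_i$ of sizes as equal as possible. Let $X_i$ be the set of points of $\Cube(V_i)$ that agree with $y$ in at least $0.50015|V_i|$ coordinates. The test accepts if Lemma~\ref{lem:williams} finds a value at least $\tau$. It never accepts a no-instance.

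Suppose that $Q(x)\ge\tau$ and $x$ is not $\Types$-typical. Then some drawn $y$ satisfies $|\langle x,y\rangle|>0.0004n$. As $Q(-x)=Q(x)$, we may assume that $x$ agrees with $y$ in more than $0.5002n$ coordinates. By Hoeffding's inequality, $x\in X_1+X_2+X_3$ with probability $1-o(1)$, and then the second test accepts.

By~\eqref{eq:entropy}, $\log|X_i|\le h(0.0003)\lceil n/3\rceil\le(1-6\cdot10^{-8})\lceil n/3\rceil$. Since $\omega\ge2$, for small $\gamma$ the second test takes $\Ostar{2^{(\omega/3-10^{-8})n}}$ time. The first test takes $\Ostar{2^{0.6665n}}$ time, and $0.6665<\frac23-10^{-8}\le\frac\omega3-10^{-8}$. Finally, we abort the preprocessing if it exceeds ten times its expected time bound. The total error probability is at most $\frac1{10}+o(1)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABV} A.~Abboud, A.~Backurs, V.~Vassilevska Williams. If the current clique algorithms are optimal, so is Valiant's parser. FOCS 2015.
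\bibitem{ALSX} Ajaykrishnan E~S, D.~Lokshtanov, S.~Saurabh, J.~Xue. After ETH: Directed Hamiltonicity in subexponential time. arXiv:2612.06420, 2026.
\bibitem{ACW} J.~Alman, T.~M.~Chan, R.~Williams. Polynomial representations of threshold functions and algorithmic applications. FOCS 2016.
\bibitem{ADV} J.~Alman, R.~Duan, V.~Vassilevska Williams, Y.~Xu, Z.~Xu, R.~Zhou. More asymmetry yields faster matrix multiplication. SODA 2025.
\bibitem{ALPPW} J.~Alman, B.~Li, N.~Pant, K.~Pratt, R.~Williams. Finding hypercliques faster than brute force. arXiv:2611.05082, 2026.
\bibitem{AV} J.~Alman, V.~Vassilevska Williams. OV graphs are (probably) hard instances. ITCS 2020.
\bibitem{BGS} H.~Bennett, A.~Golovnev, N.~Stephens-Davidowitz. On the quantitative hardness of CVP. FOCS 2017.
\bibitem{BS} I.~Bliznets, D.~Sagunov. Solving Target Set Selection with bounded thresholds faster than $2^n$. arXiv preprint, July 2018.
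\bibitem{CIMY} T.~M.~Chan, R.~Itakura, Z.~Ma, Y.~Yu. The 3-uniform hyperclique hypothesis is false. arXiv:2611.06813, 2026.
\bibitem{Fis} N.~Fischer. The hyperclique hypothesis is false. arXiv:2611.03880, 2026.
\bibitem{FK} A.~Frieze, R.~Kannan. Quick approximation to matrices and applications. \emph{Combinatorica} 19, 1999.
\bibitem{Gin} J.~Ginibre. General formulation of Griffiths' inequalities. \emph{Communications in Mathematical Physics} 16, 1970.
\bibitem{HJ} N.~Howgrave-Graham, A.~Joux. New generic algorithms for hard knapsacks. EUROCRYPT 2010.
\bibitem{Kut} K.~Kutzkov. Accumulating pruning constraints: New exact polynomial-space algorithms for Max 2-SAT. arXiv:2610.39992, 2026.
\bibitem{Maj} R.~Majdoddin. Lowered crossover points of Anthropic's subexponential 3-SAT algorithm. arXiv:2610.41622, 2026.
\bibitem{Wil} R.~Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. \emph{Theoretical Computer Science} 348, 2005. Preliminary version in ICALP 2004.
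\end{thebibliography}

\end{document}
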